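# Classification of global solutions and multi-bubble grow-up for the Smoluchowski–Poisson system in planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the large-time behaviour of all global solutions of the parabolic-elliptic Patlak–Keller–Segel system with Dirichlet potential. The mass and the smooth bounded planar domain are arbitrary, and no symmetry is assumed. A global solution either converges to a steady state or splits into $k$ bubbles of mass $8\pi$. In the second case the $k$ scales lock into explicit ratios, and the maximum of the density is $\exp\big((2\sqrt{2\kappa}+o(1))\sqrt t\big)$, where $\kappa\ge0$ is computed from the Green function. At nondegenerate configurations with $\kappa>0$ we find the exact prefactor, and we show that each such configuration is attained. In particular, grow-up with any number of bubbles occurs in suitable simply connected domains.

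*Mathematics Subject Classification:* 35B40, 35B44, 35K55, 92C17.

## 1. Introduction

### 1.1. The Smoluchowski–Poisson system

Let $\Omega\subset\mathbb R^2$ be a smooth bounded connected domain. The system
$$\rho_t=\nabla\cdot(\nabla\rho-\rho\nabla c),\qquad -\Delta c=\rho\qquad\text{in }\Omega,\tag{1.1}$$
$$\partial_n\rho-\rho\,\partial_nc=0,\qquad c=0\qquad\text{on }\partial\Omega\tag{1.2}$$
describes cells attracted by a rapidly diffusing signal, and also self-gravitating Brownian particles. Continuous initial data $\rho_0\ge0$, $\rho_0\not\equiv0$, give a unique classical solution. It is positive for $t>0$, depends continuously on $\rho_0$, and exists as long as it stays bounded. The mass $\Lambda=\int\rho$ is conserved. With $u=\nabla(c-\log\rho)$, the free energy satisfies
$$F=\int\rho\log\rho-\frac12\int\rho c,\qquad F'=-D,\qquad D=\int\rho|u|^2 .\tag{1.3}$$
Concentration is governed by the stationary solutions in the plane, or *bubbles*,
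$$U_{\lambda,\xi}(x)=\frac{8\lambda^2}{(\lambda^2+|x-\xi|^2)^2},\qquad \int_{\mathbb R^2}U_{\lambda,\xi}=8\pi .$$

### 1.2. Known results on grow-up

Solutions with $\Lambda<8\pi$ are global, while in a disc those with $\Lambda>8\pi$ blow up in finite time [3]. Radial solutions of mass $8\pi$ in the unit disc are global and unbounded [2, 19], a behaviour called *grow-up*. Confirming a prediction of Sire and Chavanis [23], Kavallaris and Souplet [16] proved that they satisfy
$$\rho(0,t)=8\exp\Big(\frac52+2\sqrt{2t}\Big)\big(1+O(t^{-1/2}\log t)\big).\tag{1.4}$$
Their proof uses barriers for the cumulative mass and is tied to radial symmetry.

The results for general domains are qualitative. Ohtsuka, Senba and Suzuki [19] studied the formation and motion of a Dirac mass when $\Lambda=8\pi$. Suzuki [24, 25] excluded boundary blow-up, and showed that grow-up requires $\Lambda=8\pi k$ and a critical point of the Hamiltonian of $k$ point vortices. This leaves three questions. Which critical points are selected? What are the profile and the rate? Does grow-up with $k\ge2$ occur at all? We address all three.

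**Remarks 1.1.** (a) In $\mathbb R^2$, grow-up solutions with finite second moment have one bubble, of scale $(\log t)^{-1/2}$. Examples were constructed in [12, 14], and Buseghin and Collot [5] proved universality. Solutions with several bubbles blowing up in *finite* time were constructed in [6].

(b) With Neumann conditions, grow-up can take place on the boundary at mass $4\pi$; see [11].

(c) The coefficient $\kappa$ below is a negative multiple of a quantity that Chang, Chen and Lin [8] introduced for the stationary problem; see [1] for $k\ge2$. The ratios of the scales that we find are those of concentrating sequences of steady states [9].

### 1.3. Heuristics and outline of the method

Suppose that the solution is nearly stationary, with bubbles at $q_1,\dots,q_k$. Then $\rho e^{-c}$ is nearly constant. This forces $\lambda_j^2=p_j\lambda^2$ for certain weights $p_j$, and the resulting profile has mass $8\pi k-8\pi\kappa\lambda^2$. The cores therefore carry a surplus $8\pi\kappa\lambda^2$. By the virial identity, the second moment $E\approx16\pi\lambda^2\log(1/\lambda)$ obeys $E'\approx-32\pi\kappa\lambda^2$. Hence $\log(1/\lambda)\approx\sqrt{2\kappa t}$.

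For $k\ge2$ this regime is formally unstable, because a narrower bubble draws mass from the others and then contracts faster. The instability develops in a time $\sqrt{\log(1/\lambda)}$, much shorter than the time $\log(1/\lambda)$ in which $\lambda$ changes. A global solution must avoid it, and this is what locks the scales together.

The proof uses no barriers for (1.1) and no spectral analysis near the bubble. It has three ingredients.

- A quantitative form of Liouville's observation, exploited in [18], that $c_{zz}-\frac12c_z^2$ is holomorphic for steady states. It bounds the distance to a bubble by the dissipation.
- Test functions that solve a linear problem in the punctured domain. For them the terms linear in $\rho-8\pi\sum\delta_{\xi_j}$ cancel, and the quadratic terms can be computed in the cores.
- A second order system for the exchange of mass between the bubbles.

Section 2 contains the statements. Section 3 collects the weak formulation and the two static tools. In Section 4 we first identify the limit measures (4.1), then derive the reduced dynamics (4.2–4.4), and finally prove the theorems (4.5–4.7).

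## 2. Main results

Let $G(x,x')=-\frac1{2\pi}\log|x-x'|+S(x,x')$ be the Dirichlet Green function. A *configuration* is a $k$-tuple $\xi$ of distinct points of $\Omega$. Set
$$W(\xi)=\sum_jS(\xi_j,\xi_j)+\sum_{i\ne j}G(\xi_i,\xi_j),\qquad c_\xi=8\pi\sum_jG(\cdot,\xi_j).$$
Near $\xi_j$ we have $c_\xi=-4\log|x-\xi_j|+h_j^\xi$, where $h^\xi_j$ is harmonic and $\nabla h^\xi_j(\xi_j)=4\pi\nabla_{\xi_j}W$. Put
$$a_j=e^{h^\xi_j(\xi_j)},\qquad p_j=\frac{a_j}{a_1+\dots+a_k}.$$
At a critical point $q$ of $W$, define
$$\kappa(q)=\lim_{r\to0}\Big(\frac1{r^2}-\frac1{\pi\sum a_j}\int_{\Omega\setminus\bigcup B_r(q_j)}e^{c_q}\Big).\tag{2.1}$$
The mean of $e^{h^q_j}$ on $\partial B_r(q_j)$ is $a_j+O(r^4)$. So the limit exists and is continuous on the critical set.

**Theorem 2.1.** *Let $\rho$ be a global solution of (1.1)–(1.2). Then one of the following holds as $t\to\infty$.*

*(i) $\rho(t)$ converges uniformly to a steady state.*

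*(ii) $\Lambda=8\pi k$ for an integer $k\ge1$. There are $\lambda(t)\to0$ and $\xi(t)$, staying in a compact set of configurations, such that*
$$\rho=\sum_{j=1}^kU_{\lambda_j,\xi_j}+\tilde\rho,\qquad \lambda_j^2=p_j(\xi)\lambda^2,\qquad \|\tilde\rho\|_1+\lambda^2\|\tilde\rho\|_\infty\to0 .\tag{2.2}$$
*All limit points of $\xi(t)$ are critical points of $W$, and they share one value $\kappa\ge0$ of (2.1). Moreover*
$$\lim_{t\to\infty}\frac{\log\|\rho(t)\|_\infty}{\sqrt t}=2\sqrt{2\kappa}.\tag{2.3}$$
*If $\kappa>0$, then $\xi(t)$ converges to a single critical point $q$.*

**Theorem 2.2.** *In case (ii), suppose that $\kappa>0$ and that $q$ is nondegenerate, or more generally that $W$ is Morse–Bott near $q$. Then*
$$\lambda(t)^{-2}=\exp\big(\Xi(q)+2\sqrt{2\kappa t}+o(1)\big).$$
*The constant $\Xi(q)$ is given by (3.10) and does not depend on the initial data.*

**Theorem 2.3.** *Let $q$ be a nondegenerate critical point of $W$ with $\kappa(q)>0$. Then some solution with smooth initial data is global and satisfies (2.2) with $\xi(t)\to q$. For every $k$, there are smooth simply connected domains that have such a critical point.*

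**Corollary 2.4.** *(i) Suppose that all critical points of the $k$-point function $W$ are nondegenerate and have $\kappa\neq0$. Then grow-up occurs at mass $8\pi k$ if and only if one of them has $\kappa>0$.*

*(ii) In the unit disc, every solution of mass $8\pi$, radial or not, is global and satisfies $\|\rho(t)\|_\infty\sim8\exp(\frac52+2\sqrt{2t})$.*

In a convex domain $W$ has no critical points for $k\ge2$ [15], so the geometry matters in Theorem 2.3. When $\kappa=0$, (2.3) gives only $\log\|\rho\|_\infty=o(\sqrt t)$, and we do not determine the exact rate.

## 3. Preliminaries

### 3.1. Weak formulation and local regularity

Call $\phi\in C^2(\overline\Omega)$ *admissible* if $\partial_n\phi=0$. Symmetrizing as in [21, 24] gives
$$\frac d{dt}\int\rho\phi=\int\rho u\cdot\nabla\phi=\mathcal T(\phi):=\int\rho\Delta\phi+\frac12\iint K_\phi\,\rho\otimes\rho,\tag{3.1}$$
where $K_\phi(x,x')=\nabla\phi(x)\cdot\nabla_xG+\nabla\phi(x')\cdot\nabla_{x'}G$. We have the standard bounds
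$$|\nabla_xG|\le C|x-x'|^{-1},\qquad |K_\phi|\le C\|\nabla\phi\|_{C^1}.\tag{3.2}$$
Near $x_0\in\partial\Omega$ they follow from a conformal chart $Z$ onto a half-disc, with $Z(x_0)=0$ and $Z$ isometric at $x_0$. Indeed, $G$ differs from $\frac1{2\pi}\log\big(|Z(x)-\overline{Z(x')}|/|Z(x)-Z(x')|\big)$ by a smooth function, and tangent Lipschitz vector fields extend by reflection. This logarithm is invariant under dilations of $Z$. Hence, within distance $r$ of $x_0$,
$$\Delta|Z|^2=4+O(r),\qquad K_{|Z|^2}=O(r).\tag{3.3}$$

We write $Gf$ for the Green potential of $f$. We shall use the Brezis–Merle inequality [4]: $\int e^{Gf}\le C(\eta)$ whenever $\|f\|_1\le4\pi-\eta$.

**Lemma 3.1.** *There are $\varepsilon_0,C>0$, depending only on $\Omega$ and $\Lambda$, with the following property. If $r\le1$ and $\int_{\Omega\cap B_r(x_0)}\rho\le m\le\varepsilon_0$ for $t\in[t_0-r^2,t_0]$, then $\rho(x_0,t_0)\le Cm/r^2$. One may allow $t_0<r^2$ if $\rho_0=0$ in $B_r(x_0)$.*

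*Proof.* Suppose that $\rho\le4s^{-2}$ on a backward subcylinder of radius $s$. Then $|\nabla c|\le C/s$ on the cylinder of half that radius, by (3.2). Moser's local estimate gives $\rho\le Cm/s^2$ at the vertex.

We now use a doubling argument as in [20]. Let $d_P$ be the parabolic distance to the parabolic boundary of the given cylinder, and maximize $d_P^2\rho$. If the maximum exceeded $4$, the previous observation would apply at the maximum point with $s=\rho^{-1/2}$ and give $1\le C\varepsilon_0$. So $d_P^2\rho\le4$ if $\varepsilon_0$ is small, and the observation applies at $(x_0,t_0)$ with $s=r/2$. For the last assertion, extend $\rho$ by zero to negative times. ∎

Wherever such bounds hold, the De Giorgi–Nash theorem also gives scale-invariant Hölder estimates.

### 3.2. Almost stationary densities

**Lemma 3.2.** *Let $v$ and $\rho=-\Delta v>0$ be smooth on a closed disc $\overline B_{2R}$. Assume that $\int\rho\le A$ and that $|v|+|\nabla v|\le A$ outside $B_R$. Set*
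$$I=\int\rho|\nabla(\log\rho-v)|^2,\qquad r_*=c_*(1+I)^{-1/2}.$$
*There are $c_*\in(0,R/16)$ and $C$, depending only on $A$ and $R$, such that the following holds if $\max v\ge C\log(1/r_*)$. There are $x_*$, $\sigma\le r_*^2$ and $\alpha\in[r_*^C,r_*^{-C}]$ such that, with $B=B_{r_*}(x_*)$, $U=U_{\sigma,x_*}$ and $\langle x\rangle^2=\sigma^2+|x-x_*|^2$,*
$$e^{-v/2}\asymp\alpha\langle x\rangle^2\ \text{ in }B,\qquad \int_B\rho^2\langle x\rangle^3\le C,\tag{3.4}$$
$$\int_B\frac{(\sqrt\rho-\sqrt U)^2}{\langle x\rangle^2}\le C\Big(I+\int_B\rho\langle x\rangle^2\Big).\tag{3.5}$$
*Moreover $\|\sqrt\rho-\sqrt U\|_{L^2(B)}\le\frac1{10}$, and $\rho$ has mass at least $7\pi$ in $B_{r_*/2}(x_*)$.*

*Proof. Step 1.* **An almost holomorphic function.** Put $P=e^{-v/2}$ and $Q=v_{zz}-\frac12v_z^2$. Then
$$P_{zz}=-\tfrac12QP,\qquad Q_{\bar z}=-\tfrac14(\rho_z-\rho v_z),\qquad\|Q_{\bar z}\|_1\le C\sqrt I .$$
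Apply the Cauchy–Pompeiu formula to $Q$ times a cut-off equal to $1$ on $B_{3R/2}$. After one integration by parts, the term containing the derivative of the cut-off is bounded on $B_{5R/4}$. So on every disc of radius $r$ contained in $B_{5R/4}$,
$$r^{2/3}\|Q\|_{L^{3/2}}\le C\delta_r,\qquad \delta_r:=r\sqrt I+r^2 .$$

Let $\mathcal P=\operatorname{span}\{1,x_1,x_2,|x|^2\}$. Every real function $P$ on a disc of radius $r$ satisfies
$$\inf_{\Pi\in\mathcal P}\|P-\Pi\|_\infty\le Cr^{2/3}\|P_{zz}\|_{L^{3/2}}.$$
Indeed, all third derivatives of $P$ are combinations of first derivatives of $P_{zz}$ and its conjugate. Nečas' inequality $\|f-\text{mean}\,f\|_{L^p}\le C\|\nabla f\|_{W^{-1,p}}$ therefore controls $D^2P$ minus its mean. The trace-free part of that mean is also controlled by $P_{zz}$, and $W^{2,3/2}\subset L^\infty$.

*Step 2.* **Iteration over scales.** Centre the discs $B_r$ at a maximum point $x_0\in B_R$ of $v$, and let $N_r=\max_{\overline B_r}P$. For $r\le4r_*$, Step 1 gives $\Pi_r\in\mathcal P$ with $|P-\Pi_r|\le C\delta_rN_r$ on $B_r$. Note that $\delta_r\le Cc_*$.

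We have $v\ge-A$, and the mean of $v$ on $B_r$ is at most $C\log(1/r)$. Thus $r^C\le N_r\le C$. By the assumption on $\max v$, there is $s\le r_*^3$ with $N_s=2P(x_0)$.

The only element of $\mathcal P$ that has, on the unit disc, minimum $1$ at the origin and maximum $2$ is $1+|x|^2$. By compactness, for small $c_*$,
$$\Pi_s=\alpha\langle x\rangle^2\quad\text{with}\quad\sigma\asymp s,\quad |x_*-x_0|\le s .$$
Sum the differences of consecutive polynomials $\Pi_{r'}$. For $r=2^is\le4r_*$ this gives
$$\|P-\Pi_s\|_{L^\infty(B_r)}\le Cr^2\sum_{r'=s,2s,\dots,r}\delta_{r'}\frac{N_{r'}}{r'^2}.$$
Since $\sum\delta_{r'}\le Cc_*$, we first obtain $\max N_r/r^2\le C\alpha$, and then
$$P=\alpha\langle x\rangle^2\big(1+O(\delta_{\langle x\rangle})\big)\quad\text{in }B.\tag{3.6}$$
This proves the first part of (3.4). The bounds on $\alpha$ follow from those on $N_r$.

*Step 3.* **The density.** Let $h=\sqrt\rho\,P/\alpha$. By (3.6), $\int_B|\nabla h|^2\langle x\rangle^{-4}\le CI$. Let $\bar h$ be the mean of $h$ on $B_{2\sigma}(x_*)$.

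The divergence of $(x-x_*)\langle x\rangle^{-6}$ is at most $-\langle x\rangle^{-6}$ outside $B_\sigma(x_*)$. Integrate it against $(h-\bar h)^2$ over $B$. The boundary term has the favourable sign, so Poincaré's inequality in $B_{2\sigma}(x_*)$ yields
$$\int_B(h-\bar h)^2\langle x\rangle^{-6}\le CI .$$
Let $\chi_\sigma$ be a cut-off at scale $\sigma$ supported in $B_{2\sigma}(x_*)$. By (3.6),
$$\int\rho\chi_\sigma=2\int\log P\,\Delta\chi_\sigma=\int U\chi_\sigma+O(\delta_\sigma).$$
Comparing the norms of $h$, $\bar h$ and $\sqrt8\,\sigma$ in $L^2(\chi_\sigma\langle x\rangle^{-4}dx)$, we find $|\bar h-\sqrt8\,\sigma|\le C\sigma\delta_\sigma$. We also find $\int_B\rho\langle x\rangle^2\ge\sigma^2$. Now (3.5) follows from
$$\sqrt\rho-\sqrt U=(h-\sqrt8\,\sigma)\langle x\rangle^{-2}+O(\delta_{\langle x\rangle}\sqrt\rho).$$
The constant in (3.5) does not depend on $c_*$. Hence $\|\sqrt\rho-\sqrt U\|_{L^2(B)}\le Cc_*$, which gives the last two assertions.

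Finally, on a dyadic region $\langle x\rangle\asymp r$ we have $\int h^2\le Cr^4$ and $\int|\nabla h|^2\le Cr^2$. Ladyzhenskaya's inequality gives $\int h^4\le Cr^6$, that is, $\int\rho^2\le Cr^{-2}$. Summation completes the proof of (3.4). ∎

### 3.3. The outer operator

Given a configuration $\xi$, take $R\le\frac14$ such that the discs $B_{4R}(\xi_j)$ are disjoint and contained in $\Omega$. Fix a radial cut-off $\chi$, equal to $1$ on $B_{2R}$ and supported in $B_{3R}$. We write
$$y_j=x-\xi_j,\quad r_j=|y_j|,\quad\chi_j=\chi(y_j),\quad d=\min_jr_j,\quad\mathcal L_\xi=\Delta+\nabla c_\xi\cdot\nabla .$$
Let $H^\xi_j(y_j)$ be the quadratic term in the Taylor expansion of $h_j^\xi$ at $\xi_j$.

In this subsection $\xi=q$ is critical and $\mathcal L=\mathcal L_q$. Near $q_j$ we have $\mathcal L=\mathcal L_0+\nabla h_j^q\cdot\nabla$, where $\mathcal L_0=\Delta-\frac4r\partial_r$ and $\nabla h^q_j=O(r)$. For a harmonic quadratic form $H$,
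$$\mathcal L_0r^2=-4,\quad\mathcal L_0(r^2H)=-4H=-\nabla H\cdot\nabla r^2,\quad\mathcal L_0r^4=0,\quad\mathcal L_0(r^4\log r)=4r^2.\tag{3.7}$$

**Lemma 3.3.** *Let $g$ be Lipschitz with $|g|+d|\nabla g|\le Cd^{11/5}$. There is a unique admissible $\psi$ that vanishes at the $q_j$ and solves $\mathcal L\psi=g$. For some numbers $\beta_j$,*
$$D^m(\psi-\beta_jr_j^4)=O(r_j^{21/5-m})\quad\text{near }q_j,\qquad m=0,1,2 .$$
*If $g=-d^{11/5}$, then $\psi\asymp d^4$.*

*Proof.* Solve $\nabla\cdot(e^{c_q}\nabla\psi)=e^{c_q}g$ outside the discs $B_\varepsilon(q_j)$, with $\psi=0$ on their boundaries and $\partial_n\psi=0$ on $\partial\Omega$. The Hardy–Poincaré inequality $\int e^{c_q}\psi^2d^{-2}\le C\int e^{c_q}|\nabla\psi|^2$ gives bounds away from the $q_j$ that are uniform in $\varepsilon$. Near $q_j$ we have $\pm\mathcal L(r^4\pm r^{21/5})\ge r^{11/5}/C$, so comparison gives $|\psi|\le Cd^4$. Let $\varepsilon\to0$. Uniqueness and the last assertion follow from the strong maximum principle, Hopf's lemma and the same barriers.

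Near $q_j$, write $\psi=r^4f$ and $r=e^{-s}$. Then $f$ is bounded and $f_{ss}-4f_s+f_{\theta\theta}=O(e^{-s/5})$. The characteristic exponents of the $m$-th Fourier mode are $2\pm\sqrt{4+m^2}$, and $\sqrt5-2>\frac15$. Hence $f=\beta_j+O(e^{-s/5})$ in $L^2(d\theta)$. Schauder estimates on dyadic annuli finish the proof. ∎

Our test functions have the form
$$\phi=\sum_j\chi_j\big[\phi_j^0+\phi^1_j\,r_j^2(1+H_j^q)+\phi_j^2\,r_j^4\log r_j\big]+\psi,\tag{3.8}$$
with constants $\phi^0_j,\phi^1_j,\phi^2_j$ and with $\psi$ as in Lemma 3.3. We denote the numbers $\beta_j$ of $\psi$ by $\beta_j(\phi)$. By (3.7), the following functions of this form exist. Constants that are not mentioned are zero.

- $\psi_*$, with $\mathcal L\psi_*=-d^{11/5}$. It satisfies $\psi_*\asymp d^4$.
- $\psi_i$, for $1\le i\le k$, with $\mathcal L\psi_i=0$ and $\phi_j^0=\delta_{ij}$.
- $\varphi$, with $\mathcal L\varphi=-4$ and $\phi^1_j=1$. By the maximum principle, $\varphi\asymp d^2$.

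Set $\mathsf C_{ij}=\int e^{c_q}\nabla\psi_i\cdot\nabla\psi_j$. This matrix is nonnegative, and its kernel consists of the constant vectors. Green's formula outside the discs $B_r(q_j)$ gives
$$\beta_i(\psi_j)=-\frac{\mathsf C_{ij}}{8\pi a_i},\qquad\sum_jp_j\beta_j(\varphi)=-\frac\kappa2 .\tag{3.9}$$
For the second identity we used $\int_{\partial B_r(q_j)}e^{c_q}\partial_r\varphi=4\pi a_jr^{-2}+8\pi a_j\beta_j(\varphi)+o(1)$.

By (3.9), there are unique $b_j$ with $\sum p_jb_j=0$ such that $\Phi=\varphi+\sum b_j\psi_j$ satisfies $\beta_j(\Phi)=-\kappa/2$ for every $j$. Let $\Psi$ be the function (3.8) with $\mathcal L\Psi=\Phi$, $\phi^1_j=-b_j/4$ and $\phi_j^2=1/4$. We define
$$\Xi(q)=\frac52+\sum_jp_j\big(\log p_j+8\beta_j(\Psi)\big).\tag{3.10}$$

## 4. Proof of the main results

### 4.1. Limit measures

Let $\rho$ be global. A *limit measure* is a weak limit $\mathfrak m$ of $\rho(t_n)$ on $\overline\Omega$, where $t_n\to\infty$. The quantization statements in this subsection are essentially those of Suzuki [25]. We include proofs, since we also need a lower bound for $F$.

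**Lemma 4.1.** *Every atom of $\mathfrak m$ lies in $\Omega$ and has mass $8\pi$. Away from the atoms, $\rho(t_n)$ converges locally uniformly.*

*Proof.* Let $x_0\in\Omega$ and $m=\mathfrak m(\{x_0\})$, and fix a small $\tau>0$. Here $o(1)$ refers to $n\to\infty$ followed by $r\to0$. Apply (3.1)–(3.2) to cut-offs. For $|t-t_n|\le\tau r^2$, both $B_r(x_0)$ and $B_{r/\tau}(x_0)$ then have mass $m+O(\tau)+o(1)$.

Let $\phi$ be $|x-x_0|^2$ cut off between the radii $r$ and $2r$. The kernel $K_\phi$ is bounded uniformly in $r$. It equals $-1/\pi+O(r)$ on $B_r\times B_r$, and it is $O(\tau)$ if one argument lies outside $B_{r/\tau}$. Hence, on this time interval,
$$\frac d{dt}\int\rho\phi=4m-\frac{m^2}{2\pi}+O(\tau)+o(1).$$
Now $\int\rho\phi$ is $o(r^2)$ at time $t_n$ and nonnegative at the times $t_n\pm\tau r^2$. Letting $\tau\to0$, we get $m\in\{0,8\pi\}$.

At a boundary point, the same argument with (3.3) gives $4m=0$. The last assertion follows from the mass estimate above and Lemma 3.1. ∎

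**Lemma 4.2.** *$F$ is bounded below. Hence $\int_1^\infty D\,dt<\infty$.*

*Proof.* Suppose that $F\to-\infty$. The inequality $-F'\ge F^2$ cannot hold for all large $t$. So there are $t_n\to\infty$ with $D\le F^2$ at $t_n$ and $\rho(t_n)\rightharpoonup\mathfrak m$. By Jensen's inequality,
$$F=\int\rho\log(\rho e^{-c/2})\ge-4\Lambda\log\Big(\frac1\Lambda\int\rho^{3/4}e^{c/8}\Big).$$
We obtain a contradiction if the last integral is at most $C(1+D)^C$ at the times $t_n$.

By Lemma 4.1 it suffices to consider a disc $B_{2R}$ centred at an atom, with $\mathfrak m(\overline B_{4R})<9\pi$. Use Lemma 3.2 with $v=c$. If its assumption on $\max v$ fails, the bound is immediate. Otherwise $e^{c/8}\le r_*^{-C}\langle x\rangle^{-1/2}$ in $B$, and
$$\int_B\frac{\rho^{3/4}}{\langle x\rangle^{1/2}}\le C\int_B\frac{U^{3/4}}{\langle x\rangle^{1/2}}+C\Big(\int_B\frac{(\sqrt\rho-\sqrt U)^2}{\langle x\rangle^2}\Big)^{3/4}\le C(1+D).$$
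The mass in $B_{4R}\setminus B_{r_*/2}(x_*)$ is at most $2\pi$. The rest of the mass has potential at most $C\log(1/r_*)$ in $B_{2R}\setminus B$. So $\int_{B_{2R}\setminus B}e^c\le r_*^{-C}$ by the Brezis–Merle inequality, and Hölder's inequality concludes. ∎

**Proposition 4.3.** *Either $\rho(t)$ converges uniformly to a steady state, or $\Lambda=8\pi k$ and every limit measure equals $8\pi\sum_{j=1}^k\delta_{q_j}$ for some configuration $q$.*

*Proof.* By (3.1), $\|\rho_t\|_*\le\sqrt{\Lambda D}$ in the dual Lipschitz norm. Therefore
$$\sup_{|s|\le1}\|\rho(t+s)-\rho(t)\|_*\to0,\tag{4.1}$$
and every limit measure $\mathfrak m$ is attained along a sequence on which $D\to0$. Since $c\ge0$, we have $4\int|\nabla\sqrt{\rho e^{-c}}|^2\le D$. So, away from its atoms, $\mathfrak m$ is a constant multiple of $e^{G\mathfrak m}$. This function is not integrable near an atom. Hence $\mathfrak m$ is either purely atomic or a steady state $\rho_*$.

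In the latter case we argue in the manner of [13]. By Lemma 3.1, for large $t$, closeness to $\rho_*$ in $\|\cdot\|_*$ implies uniform closeness. Put $\bar\rho=\Lambda e^c/\int e^c$ and $J(c)=\frac12\int|\nabla c|^2-\Lambda\log\int e^c$. Then
$$F=J(c)+\int\rho\log(\rho/\bar\rho)+\Lambda\log\Lambda .$$
Near $\rho_*$, Poincaré's inequality bounds both $\|\rho-\bar\rho\|_2^2$ and the middle term by $CD$.

The functional $J$ is analytic on $H^2\cap H^1_0$. Its $L^2$ gradient is $\rho-\bar\rho$, and its Hessian is a self-adjoint Fredholm operator. The Łojasiewicz–Simon inequality [10, 22] gives $|J(c)-J(G\rho_*)|^{1-\vartheta}\le C\|\rho-\bar\rho\|_2$ near $G\rho_*$, for some $\vartheta\in(0,\frac12]$. Thus
$$\|\rho_t\|_*\le-C\frac d{dt}(F-F_\infty)^\vartheta$$
near $\rho_*$, where $F_\infty=\lim F$. Once the solution is close enough to $\rho_*$, it stays close, has finite length, and converges. ∎

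### 4.2. Moments and energy of concentrated solutions

From now on $\Lambda=8\pi k$, and $\rho$ is weakly close to $8\pi\sum\delta_{\xi_j}$ with $\xi$ in a fixed compact set of configurations. The solution need not be global. We use the notation of Subsection 3.3 with a fixed $R$.

By the implicit function theorem, we can choose the centres $\xi_j(t)$ so that $\int\rho\chi_jy_j=0$. Put
$$\mu_j=\int\rho\chi_j-8\pi,\qquad E_j=\int\rho\chi_jr_j^2,\qquad E=\sum_jE_j+\int\rho\Big(1-\sum_j\chi_j\Big)\asymp\int\rho d^2,$$
$$L=\tfrac12\log(1/E),\qquad w=E/L .$$

Take for $\phi$ one of $\chi_j$, $\chi_jy_j$ and $\chi_jr_j^2$. Then $K_\phi$ is smooth near every pair $(\xi_i,\xi_l)$, also when $i=l$. Expand it to first order there. The first moments vanish, so (3.1) gives
$$\mu_j'=O(E),\qquad\xi'=4\pi\nabla W(\xi)+O(E+|\mu|),\qquad E_j'=-4\mu_j-\frac{\mu_j^2}{2\pi}+O(E).\tag{4.2}$$
Also $\sum\mu_j=-\int\rho(1-\sum\chi_j)=O(E)$.

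If $\rho\le1$ on $\{d\ge R/2\}$, then $v=c-\xi_j'\cdot y_j$ satisfies the bounds of Lemma 3.2 in $B_{2R}(\xi_j)$ with a fixed $A$. Let $c_*$ be the corresponding constant and $r_0=c_*/4$. We call the solution *concentrated* on a time interval if
$$E\le E_*,\qquad|\mu|\le A_1E,\qquad\rho\le1\ \text{ on }\{d\ge r_0\}.\tag{4.3}$$
Here $A_1$ is a fixed constant and $E_*$ is as small as needed. In this regime $|E'|\le CE$.

We next remove the motion of the centres from the energy. Let $F_0=8\pi(\log8-1)$, the free energy of a bubble in the plane, and set
$$\tilde F=F+32\pi^2W(\xi)-kF_0,\qquad\tilde D=\int\rho|u-V|^2,\qquad V=\nabla\sum_j\chi_j\,\xi_j'\cdot y_j .$$
By the computation leading to (4.2), each of $\int\rho u\cdot V$, $\int\rho|V|^2$ and $32\pi^2\frac d{dt}W(\xi)$ equals $8\pi|\xi'|^2+O(E)$. Hence
$$\tilde F'=-\tilde D+O(E),\qquad\tilde D\le D+CE.\tag{4.4}$$
Write $\omega=(\tilde D+E)^{1/2}$.

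**Lemma 4.4.** *Assume (4.3) and $\tilde D\le1$. Then there are $\sigma_j>0$ and points $x_j$ with $\sigma_j^2\le Cw$ and $|x_j-\xi_j|\le C\omega\sqrt E$, such that*
$$\int_{B_{r_0}(\xi_j)}\frac{\big(\sqrt\rho-\sqrt{U_{\sigma_j,x_j}}\big)^2}{\sigma_j^2+|x-x_j|^2}\le C\omega^2,\qquad\int_{B_{r_0}(\xi_j)}|\rho-U_{\sigma_j,\xi_j}|\,r_j\le C\omega\sqrt E .\tag{4.5}$$
*Moreover*
$$|\tilde F|\le C\omega L\sqrt E.\tag{4.6}$$

*Proof. Step 1.* **The cores.** For small $E$ the maximum of $v=c-\xi_j'\cdot y_j$ is large, so Lemma 3.2 applies with $I\le\tilde D$. We use its notation, with $\sigma_j=\sigma$ and $x_j=x_*$. The $L^2$ closeness of $\sqrt\rho$ and $\sqrt U$ on $B_\sigma(x_j)$ gives $\sigma+|x_j-\xi_j|\le C\sqrt E$. So $B\supset B_{2r_0}(\xi_j)$, and the right side of (3.5) is at most $C\omega^2$.

Restrict (3.5) to $\langle x\rangle\le E^{1/4}$. This shows that $\int U\langle x\rangle^2\le CE$ on that set, whence $\sigma^2L\le CE$.

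By the Cauchy–Schwarz inequality, for any function $g$,
$$\int_B|\rho-U||g|\le C\omega\Big(\int_B(\rho+U)\langle x\rangle^2g^2\Big)^{1/2}.\tag{4.7}$$
Take $g=\langle x\rangle$ and use $\int\rho\chi_jy_j=0$. This gives the bound on $|x_j-\xi_j|$. The second part of (4.5) follows, because $\int|U_{\sigma,x_j}-U_{\sigma,\xi_j}|r_j\le C|x_j-\xi_j|$.

*Step 2.* **The energy.** Let $\hat U$ be the sum of the $k$ functions $U1_B$. By the mean value property and direct computation,
$$F[\hat U]=kF_0-32\pi^2W(x_1,\dots,x_k)+O(E).$$
So it suffices to compare $F[\rho]$ with $F[\hat U]$.

Outside the discs $B$, the density has mass $O(E)$ and entropy $O(EL)$, and the potentials are bounded. In $B$, both $c$ and $G\hat U$ are at most $C\log(1/\langle x\rangle)$, by (3.4). Therefore (4.7) gives
$$\int(\rho-\hat U)(c+G\hat U)=O(\omega L\sqrt E).$$
For the entropy in $B$, the mean value theorem and (3.5) give
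$$\int_B|\rho\log\rho-U\log U|\le C\omega\Big(\int_B\big[\rho(1+\log^2\rho)+U(1+\log^2U)\big]\langle x\rangle^2\Big)^{1/2}.$$
The last integral is $O(EL^2)$. This is clear for the term in $U$, and on the set where $\rho\le(E\langle x\rangle)^{-2}$. On the remaining set $\log^2\rho\le C\sqrt\rho\le CE\langle x\rangle\rho$, and we use (3.4). This proves (4.6). ∎

We set $\sigma_j=0$ at times when $\tilde D>1$. A concentrated solution is called *trapped* if
$$|\tilde F|\le A_2EL^2,\tag{4.8}$$
where $A_2$ is a large fixed constant.

**Lemma 4.5.** *In the second case of Proposition 4.3, the solution is trapped for all large $t$.*

*Proof.* We have $E\to0$ and $\mu\to0$. The bound $\rho\le1$ on $\{d\ge r_0\}$ follows from Lemma 4.1.

Suppose that $m:=|\mu(t_0)|>A_1E(t_0)$ with $A_1$ large. Since $\sum\mu_j=O(E)$, some $\mu_j(t_0)$ is at least $m/C$. By (4.2), on $[t_0,t_0+\tau]$ with $\tau\le1$ we have
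$$E\le C(\tau+A_1^{-1})m,\qquad|\mu-\mu(t_0)|\le C\tau m .$$
For small $\tau$ it follows that
$$E_j(t_0+\tau)\le m\big(A_1^{-1}-\tau/C+C\tau(\tau+A_1^{-1})\big).$$
This is negative if we fix $\tau$ small and then take $A_1$ large. So (4.3) holds.

Next suppose that $\mp\tilde F(t_0)>A_2\mathcal E$, where $\mathcal E=(EL^2)(t_0)$. Put $g(s)=\mp\tilde F(t_0\pm s)$ for $0\le s\le1$. By (4.4) and (4.6), for large $A_2$,
$$g'\ge\tfrac12\min\{1,\ g^2/(C\mathcal E)\}.$$
The minimum equals $1$ after a time $C/A_2\le\frac12$. So $g(1)-g(0)\ge\frac14$. For large $t_0$ this contradicts (4.4) and Lemma 4.2. ∎

We write $f=\overline O(g)$ if $\int_J|f|\,dt\le C\sup_Jg$ for every interval $J$ of length at most $1$. The symbol $\overline o$ is defined likewise. For a trapped solution, (4.4) gives
$$\tilde D=\overline O(EL^2).\tag{4.9}$$
Call a time *good* if $\tilde D\le EL^6$. In a unit interval, the times that are not good have measure at most $CL^{-4}$.

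### 4.3. The flux formula

**Lemma 4.6.** *Assume (4.3). Let $\phi$ be admissible with $\|\phi\|_{C^2}\le\Gamma$. Suppose that $\phi=\phi^0_j+\phi_j^1r_j^2+f_j(y_j)$ in $B_R(\xi_j)$, where $|D^mf_j|\le\Gamma r_j^{4-m}\log(1/r_j)$ for $m\le2$. Then*
$$\mathcal T(\phi)=\int\rho\,\mathcal L_\xi\phi+\sum_j\Big(32\pi\phi_j^1+\int_{B_{r_0}}\frac{32\sigma_j^4\,y\cdot\nabla f_j(y)}{|y|^2(\sigma_j^2+|y|^2)^3}\,dy\Big)+O(\Gamma EL\omega).$$

*Proof.* We may take $\Gamma=1$. Define $K_\phi(\xi_j,\xi_j)=-\phi^1_j/\pi$ by continuity, and let $\nu=\rho-8\pi\sum\delta_{\xi_j}$. Since $\nabla\phi(\xi_j)=0$, we have the exact identity
$$\mathcal T(\phi)=\int\rho\,\mathcal L_\xi\phi+32\pi\sum_j\phi_j^1+\frac12\iint K_\phi\,\nu\otimes\nu .$$
Write $\nu=\nu_0+\sum\nu_j$, where $\rho_j=\rho1_{B_{r_0}(\xi_j)}$ and $\nu_j=\rho_j-(\int\rho_j)\delta_{\xi_j}$. The measure $\nu_0$ has total variation $O(E)$. It is carried by the centres and by $\{d\ge r_0\}$. For $x$ in this set, $|K_\phi(x,x')-K_\phi(x,\xi_j)|\le C|x'-\xi_j|$. So all terms containing $\nu_0$ are $O(E^{3/2})$.

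Each $\nu_j$ has zero mass and first moment $O(E)$, so it integrates smooth functions to $O(E)$. Also $\int|\nabla\phi|\,d|\nu_i|=O(\sqrt E)$. Hence the terms $\nu_i\otimes\nu_j$ with $i\ne j$ are $O(E^{3/2})$, and so is the contribution of $S$ when $i=j$.

There remains the logarithmic part of $G$ tested against $\nu_j\otimes\nu_j$. Take $\xi_j=0$. The quadratic part of $\phi$ gives a constant kernel, which contributes nothing. The part $f_j$ contributes $\frac12\iint\mathsf k\,\rho_j\otimes\rho_j$, where
$$\mathsf k(x,x')=\mathsf k_0(x,x')-\mathsf k_0(x,0)-\mathsf k_0(0,x'),\qquad \mathsf k_0=-\frac{(\nabla f_j(x)-\nabla f_j(x'))\cdot(x-x')}{2\pi|x-x'|^2}.$$
For $|x'|\le|x|$ we have $|\mathsf k|\le C|x||x'|\log(1/|x|)$. This follows from the bound on $D^2f_j$ if $|x'|\ge|x|/2$, and from the mean value theorem in $x'$ otherwise.

If $\tilde D>1$, the whole term is $O(EL)$, as required. If $\tilde D\le1$, then (4.5) allows us to replace $\rho_j$ by $U_{\sigma_j,0}1_{B_{r_0}}$ with an error $O(EL\omega)$. For this radial density, Newton's theorem gives the value
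$$\int_{B_{r_0}}U_{\sigma_j,0}\,\frac{y\cdot\nabla f_j}{2\pi|y|^2}\,m(|y|)\,dy .$$
Here $m(r)=8\pi\sigma_j^2/(\sigma_j^2+r^2)+O(\sigma_j^2)$ is its mass outside $B_r$. The formula follows. ∎

Now let $q$ be critical, let the solution be trapped, and assume that $|\xi-q|\le\delta$ with $\delta$ small. The diffeomorphism $\Theta(x)=x-\sum\chi_j(x)(\xi_j-q_j)$ is a translation near each $\xi_j$ and the identity near $\partial\Omega$. For $\phi$ as in (3.8), we define $\phi^\xi$ by centring the bracket at $\xi_j$, replacing $H^q_j$ by $H^\xi_j$, and replacing $\psi$ by $\psi\circ\Theta$.

In the variable $y_j$, the operator $\partial_t+\mathcal L_\xi$ is $\partial_t+\mathcal L_0+(\nabla h_j^\xi-\xi_j')\cdot\nabla$. By (4.2), $\nabla h^\xi_j(\xi_j)-\xi_j'=O(E)$. The quadratic terms involving $H_j^\xi$ cancel by (3.7). The remaining coefficients are smooth in $\xi$, and $|\xi'|\le C(\delta+E)$. Consequently
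$$(\partial_t+\mathcal L_\xi)\phi^\xi=(\mathcal L\phi)\circ\Theta+O(\delta d^3+Ed).$$

Up to $O(\sigma^{11/5})$, the core integral in Lemma 4.6 equals $64\pi\sigma^2$ for $f=r^4$, and $16\pi\sigma^2(4\log\sigma+3)$ for $f=r^4\log r$. To the same accuracy it vanishes for $r^2H$ and for the remainder in Lemma 3.3. We used
$$\int_0^\infty \frac{s\,ds}{(1+s)^3}=\int_0^\infty \frac{s\log s\,ds}{(1+s)^3}=\frac12 .$$
Together with (4.9), this gives
$$\begin{aligned}\frac d{dt}\int\rho\phi^\xi={}&\int\rho\,(\mathcal L\phi)\circ\Theta+\sum_j\Big[32\pi\phi_j^1+64\pi\beta_j(\phi)\sigma_j^2+16\pi\phi_j^2\,\sigma_j^2(4\log\sigma_j+3)\Big]\\&+O\Big(\delta\int\rho d^3\Big)+\overline O(E^{11/10}).\end{aligned}\tag{4.10}$$

### 4.4. The reduced dynamics

Set
$$X=\int\rho\varphi^\xi,\qquad X_j=\int\rho\chi_jr_j^2(1+H_j^\xi),\qquad M_j=\int\rho\psi_j^\xi-8\pi .$$
Below, $a_j$ and $p_j$ are evaluated at $q$.

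**Proposition 4.7.** *Let the solution be trapped on $[t_1,t_2]$ with $|\xi-q|\le\delta$, where $\delta$ and $E_*$ are small. Let $\mathcal I=[t_1+C\log L(t_1),t_2]$. If $\rho\le Cwd^{-4}$ at time $t_1$, we may take $\mathcal I=[t_1,t_2]$. The following hold on $\mathcal I$.*

*(a) $\int\rho d^4\le Cw$ and $\int\rho d^{11/5}=\overline O(w)$. In particular $X-E$, $X_j-E_j$, $M_j-\mu_j$ and $E-\sum E_j$ are $O(w)$.*

*(b) At good times, $E_j=16\pi\sigma_j^2L+O(w\log L)$.*

*(c) With $\delta'=\delta+L^{-1}\log L$,*
$$X'=\frac4L\sum_j\beta_j(\varphi)E_j+\overline O(\delta'w),\qquad X_j'=-4M_j+\overline O(w),$$
$$M_j'=-\frac1{2\pi L}\sum_i\mathsf C_{ij}\frac{E_i}{a_i}+\overline O(\delta'w).$$

*Proof.* (a) For $\phi=\varphi$, the terms $-4\Lambda$ and $32\pi k$ in (4.10) cancel. So $X'=\overline O((\delta+L^{-1})E)$. Since $X\asymp E$ and $|L'|\le C$, we obtain $w(s)\le Ce^{\gamma|t-s|}w(t)$, with $\gamma$ as small as we wish.

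For $Y=\int\rho\psi_*^\xi\asymp\int\rho d^4$, formula (4.10) gives
$$Y'+C^{-1}\int\rho d^{11/5}\le\overline O(w).$$
By Gronwall's lemma,
$$\frac{Y(t)}{w(t)}\le C+Ce^{-(t-t_1)/C}\,\frac{Y(t_1)}{w(t_1)} .$$
The last ratio is always $O(L(t_1))$, and it is bounded under the additional assumption. This proves the first bound. The second follows by integration. In the first case we enlarge the constant in the definition of $\mathcal I$, so that (a) also holds one unit of time earlier.

(b) Fix $t_0\in\mathcal I$ and put $\ell=L(t_0)^{-2}$. Apply Lemma 4.6 to
$$\phi=\chi_j\frac{r_j^4}{\tau+r_j^2},\qquad\tau=\ell^2+t_0-t,\qquad \max(t_1,t_0-1)\le t\le t_0,$$
with $\Gamma=CL^4$. A direct computation gives
$$(\partial_t+\mathcal L_0)\frac{r^4}{\tau+r^2}=r^4\Big(\frac{8r^2}{(\tau+r^2)^3}-\frac{11}{(\tau+r^2)^2}\Big)\le0 .$$
So $(\partial_t+\mathcal L_\xi)\phi\le C(\phi+d^4+Ed)$. The core integral is at most $Cw/\tau$. At the initial time, $\int\rho\phi=O(w\log L)$. Integrating, we get at time $t_0$
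$$\int_{r_j\ge\ell}\rho\chi_jr_j^2\le Cw\log L .$$

If $t_0$ is good, then $\omega^2\le2EL^6$. By Lemma 4.4, the norms of $r_j\sqrt\rho$ and $r_j\sqrt{U_{\sigma_j,\xi_j}}$ in $L^2(B_\ell(\xi_j))$ differ by $O(\sqrt E/L)$. Finally, since $\sigma_j^2\le Cw$,
$$\int_{B_\ell(\xi_j)}U_{\sigma_j,\xi_j}r_j^2=16\pi\sigma_j^2\log(\ell/\sigma_j)+O(\sigma_j^2)=16\pi\sigma_j^2L+O(w\log L).$$

(c) By (b) and the bound on the measure of the other times,
$$64\pi\sigma_j^2=4E_j/L+\overline O(wL^{-1}\log L).$$
Insert this and (a) into (4.10), and use (3.9). ∎

The relative sizes of the bubbles are measured by
$$\zeta_j=\frac{E_j}{p_j\sum_iE_i}-1,\qquad\sum_jp_j\zeta_j=0,\qquad|\zeta|^2:=\sum_jp_j\zeta_j^2 .$$

**Lemma 4.8.** *In Proposition 4.7, let $t\in\mathcal I$. Assume either that $[t-\sqrt{L(t)},t]\subset\mathcal I$, or that $\mathcal I=[t_1,t_2]$ and $\mu(t_1)=0$. Then $|\mu|\le CE/\sqrt L$ at time $t$.*

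*Take a sequence of such solutions and times $t_n$, with $\delta\to0$ and $\sup E\to0$. A subsequence of $s\mapsto\zeta(t_n+s\sqrt{L(t_n)})$ converges locally uniformly, on the limit interval, to a solution of*
$$a_j\zeta_j''=\frac2\pi\sum_i\mathsf C_{ij}\zeta_i .\tag{4.11}$$
*The derivative $\zeta_j'$ is the limit of $-4\mu_j\sqrt L/(p_jE)$. The limit satisfies $(|\zeta|^2)''\ge|\zeta|^2/C$.*

*Proof.* Consider an interval of length $O(\sqrt L)$. By (c), $E$ is constant there up to a factor $1+O(L^{-1/2})$, and $M_j$ oscillates by $O(E/\sqrt L)$. On an interval of length $\sqrt L$, the equation for $X_j$ shows that the mean of $M_j$ is $O(E/\sqrt L)$. If no such interval is available, use $M_j(t_1)=O(w)$. This proves the first assertion.

The Arzelà–Ascoli theorem, applied to the integrated form of (c), gives (4.11). The matrix $\mathsf C$ is positive definite on $\{\sum p_j\zeta_j=0\}$, which gives the last inequality. ∎

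**Lemma 4.9.** *In Proposition 4.7, suppose that $[t_0-1,t_0]\subset\mathcal I$ and that $E_j\ge E/C$ at time $t_0$ for all $j$. Put $\lambda_j^2=E_j/(16\pi L)$ at that time. Then, at time $t_0$,*
$$\Big\|\rho-\sum U_{\lambda_j,\xi_j}\Big\|_1+w\Big\|\rho-\sum U_{\lambda_j,\xi_j}\Big\|_\infty\to0\quad\text{as }E(t_0)\to0,$$
*uniformly with respect to the solution.*

*Proof.* The interval $J=[t_0-CL^{-4},t_0]$ contains a good time. At that time $\sigma_j/\lambda_j\to1$ by (b). By Lemma 4.4, $\lambda_j^2\rho(\xi_j+\lambda_j\,\cdot)$ tends to $U_{1,0}$ in $L^1_{\rm loc}$ at that time. For $f\in C^1_c(\mathbb R^2)$, (4.9) gives
$$\int_J\Big|\frac d{dt}\int\rho f(y_j/\lambda_j)\Big|\,dt\le\frac C{\lambda_j}\int_J\tilde D^{1/2}dt\le\frac C{\lambda_j}(L^{-4}EL^2)^{1/2}\le\frac C{\sqrt L}.$$
So the rescaled densities converge weakly to $U_{1,0}$, uniformly on $J$. The limits have no atoms, and together they carry all of the mass $8\pi k$.

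During a time $w$ the centres move by $o(\sqrt w)$. Apply Lemma 3.1 with radius a small fixed multiple of $\sqrt w$. It shows that $w\rho$ is bounded, and that it is small where $d/\sqrt w$ is large. The Hölder estimates then turn weak convergence into locally uniform convergence. Both assertions follow. ∎

### 4.5. Proof of Theorem 2.1

Assume the second case of Proposition 4.3. By Lemma 4.5 the solution is eventually trapped, and $E\to0$. By (4.1) and (4.2), the limit set $\Sigma$ of $\xi(t)$ consists of critical points. Since $F$ converges and $\tilde F\to0$, the function $W$ has a single value $W_\infty$ on $\Sigma$.

*Step 1.* **Motion of the centres.** The function $W$ is real analytic. By Łojasiewicz's inequality, $|W-W_\infty|^{1-\vartheta}\le C|\nabla W|$ near $\Sigma$, for some $\vartheta\in(0,\frac12]$. Let $g=W(\xi)-W_\infty$. We have $g'\ge2\pi|\nabla W|^2-CE^2$ and $|E'|\le CE$. Hence
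$$\frac d{dt}\Big(g\,(g^2+E^2)^{(\vartheta-1)/2}\Big)\ge\frac{|\nabla W|^2}{C(|\nabla W|+E^{1-\vartheta})}-CE^\vartheta\ge\frac{|\nabla W|}C-CE^\vartheta .$$
For large $t<t'$ it follows that
$$\int_t^{t'}|\xi'|\le C|g(t)|^\vartheta+C|g(t')|^\vartheta+C\int_t^{t'}E^\vartheta .\tag{4.12}$$

*Step 2.* **Locking of the scales.** Let $t_n\to\infty$ with $\xi(t_n)\to q$, and put $L_n=L(t_n)$. For $|t-t_n|\le L_n^{3/4}$ we have $E\le E(t_n)^{1/2}$. By (4.12), $\xi\to q$ uniformly on these intervals, so Proposition 4.7 applies there.

Lemma 4.8 yields a solution of (4.11) on all of $\mathbb R$. It is bounded, because $E_j\ge0$. A bounded convex function on $\mathbb R$ is constant, so the last inequality of that lemma forces $\zeta\equiv0$.

The sequence was arbitrary. Hence $E_j/E-p_j(\xi(t))\to0$ as $t\to\infty$. Lemma 4.9 now gives (2.2), with
$$\lambda^2=E/(16\pi L).\tag{4.13}$$

*Step 3.* **The rate.** Along the same sequence, Proposition 4.7(c) and (3.9) give $X'/X=-2\kappa(q)/L+\overline o(1/L)$ on $[t_n,t_n+\sqrt{L_n}]$. Since $\log X=-2L+O(1/L)$, we obtain
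$$L(t_n+s)^2-L_n^2=2\kappa(q)s+o\big(\sqrt{L_n}\big)\qquad\text{uniformly for }0\le s\le\sqrt{L_n}.\tag{4.14}$$

Suppose that $\kappa(q)\ne0$ for some $q\in\Sigma$. By (4.14) and the continuity of $\kappa$, there is a neighbourhood $\mathcal V$ of $q$ with the following property. If $t$ is large and $\xi(t)\in\mathcal V$, then the increment of $L^2$ over $[t,t+\sqrt{L(t)}]$ has the sign of $\kappa(q)$ and modulus at least $|\kappa(q)|\sqrt{L(t)}$.

Start at a large time $t_n$ and iterate these steps for as long as $\xi$ stays in $\mathcal V$. Over this period,
$$\int E^\vartheta dt\le C\int_{L_{\min}}^\infty se^{-2\vartheta s}\,ds,\qquad L_{\min}=\inf_{t\ge t_n}L(t).$$
The right side tends to zero as $n\to\infty$. By (4.12), for large $n$ the curve $\xi$ never leaves $\mathcal V$ and has finite length. So $\xi(t)\to q$. Since $L\to\infty$, we must have $\kappa(q)>0$.

In the remaining case $\kappa=0$ on all of $\Sigma$. In both cases, summing (4.14) gives $L^2=2\kappa t+o(t)$. With (2.2) and (4.13), this proves (2.3). ∎

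### 4.6. Proof of Theorem 2.2

Here we can take $\vartheta=\frac12$. By (4.12), the remaining length $l(t)=\int_t^\infty|\xi'|$ satisfies $l\le-Cl'+Ce^{-\sqrt t/C}$. Hence $|\xi-q|\le Ce^{-\sqrt t/C}$, and we may use (4.10) with $\delta=o(1/L)$.

Put
$$\hat X=X+\sum b_jM_j,\qquad \hat Y=\int\rho\Psi^\xi,\qquad s=\sum\sigma_j^2 .$$
By Lemma 4.8, $\hat X\sim E$. Since $\sum p_jb_j=0$, $E_j\sim p_jE$ and $\int\rho d^3\le C\sqrt{Ew}$, we also have
$$\hat Y=-\frac14\sum b_jE_j+O\Big(\int\rho d^3\Big)=o(E).$$
Formula (4.10), applied to $\Phi$ and to $\Psi$, gives
$$\hat X'=-32\pi\kappa s+\overline o(w/L),\tag{4.15}$$
$$\hat Y'=\hat X-16\pi\sum_j\sigma_j^2\Big(\log\frac1{\sigma_j}-\frac34-4\beta_j(\Psi)\Big)+\overline o(w).\tag{4.16}$$

Define $N(t)\to\infty$ by $\hat X=16\pi Ne^{1-\Xi-2N}$. Then $N\sim L$, and $\lambda^2\sim e^{1-\Xi-2N}$ by (4.13). At good times $\sigma_j^2\sim p_j\lambda^2$, so
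$$\log\frac1{\sigma_j}=N+\frac12(\Xi-1-\log p_j)+o(1).$$
By (3.10), the sum in (4.16) then equals $sN+o(w)$. The other times contribute $\overline O(EL^{-4})$.

Eliminating $s$ between (4.15) and (4.16), we find $N\hat X'=-2\kappa(\hat X-\hat Y')+\overline o(w)$. Equivalently,
$$(N^2-N)'=2\kappa-2\kappa\,\hat Y'/\hat X+\overline o(1/L).$$
Integrate the middle term by parts, using $\hat Y/\hat X\to0$ and $\hat X'/\hat X=\overline O(1/L)$. Since $L\sim\sqrt{2\kappa t}$, the result is
$$N^2-N=2\kappa t+o(\sqrt t).$$
Thus $N=\sqrt{2\kappa t}+\frac12+o(1)$, which proves the theorem. ∎

### 4.7. Proofs of Theorem 2.3 and Corollary 2.4

*Proof of Theorem 2.3.* We use a finite-dimensional shooting argument of the kind employed in [17].

*Step 1.* **Initial data.** Write $\xi-q=\xi^++\xi^-$ according to the positive and negative eigenspaces of $D^2W(q)$. By (3.9), we can fix $\eta>0$ such that $|\zeta|\le\eta$ implies $|\zeta_j|\le\frac12$ for all $j$ and
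$$\sum_j\beta_j(\varphi)E_j\le-\frac\kappa4\sum_jE_j .\tag{4.17}$$

Let $\varepsilon>0$ be small. Let $f_j$ be a bubble centred at $0$, multiplied by a radial cut-off supported in $B_{r_0/4}$, and normalized to have mass $8\pi$. Choose its scale so that $\int f_j|y|^2=p_j\varepsilon$. Consider the product of balls
$$\mathcal B=\Big\{(\xi^+,\zeta):\ |\xi^+|\le\sqrt\varepsilon,\ \ \sum p_j\zeta_j=0,\ \ |\zeta|\le\eta\Big\},$$
which may reduce to a point. For a parameter in $\mathcal B$, take
$$\rho_0(x)=\sum_j\frac1{1+\zeta_j}\,f_j\Big(\frac{x-q_j-\xi_j^+}{\sqrt{1+\zeta_j}}\Big).$$
At time $0$, the pair $(\xi^+,\zeta)$ equals the parameter. Also $\xi^-=0$, $\mu=0$, $E=\varepsilon$ and $\rho_0\le Cwd^{-4}$. Direct computation gives $\tilde F=O(EL)$. Put
$$\mathcal U(t)=\max\big\{|\xi^+(t)|/\sqrt\varepsilon,\ |\zeta(t)|/\eta\big\}.$$

*Step 2.* **A priori bounds.** We claim that, for small $\varepsilon$, the solution exists and satisfies
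$$E\le2\varepsilon,\qquad|\mu|\le E,\qquad|\xi^-|\le\sqrt\varepsilon,\qquad\|\rho\|_\infty\le E^{-2}\tag{4.18}$$
for as long as $\mathcal U\le1$. Under (4.18) we have $E\ge\varepsilon e^{-Ct}$, so the solution cannot blow up. It therefore suffices to improve each bound strictly.

First we check that the solution is trapped. Lemma 3.1 gives $\rho\le1$ on $\{d\ge r_0\}$, so (4.3) holds. Suppose that $\tilde F=A_2EL^2$ at some time. Then (4.4) and (4.6) give $\tilde F'\le-A_2^2EL^2/C$, whereas $(A_2EL^2)'\ge-CA_2EL^2$. So the upper bound in (4.8) persists if $A_2$ is large.

For the lower bound, put $\rho_j=\rho1_{B_R(\xi_j)}$. Taylor expansion gives
$$\tilde F=\sum_j\Big(\int\rho_j\log\rho_j+\frac1{4\pi}\iint\log|x-x'|\,\rho_j\otimes\rho_j-F_0\Big)+O(EL).$$
For $f\ge0$ of mass $m$, the logarithmic Hardy–Littlewood–Sobolev inequality [7] reads
$$\int f\log f+\frac2m\iint\log|x-x'|\,f\otimes f\ge m\big(\log(m/\pi)-1\big).$$
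Here $m=8\pi+O(E)$, and the double integral is $O(L)$ because $\rho\le E^{-2}$. Hence $\tilde F\ge-CEL$.

Proposition 4.7 now applies from time $0$, with $\delta=2\sqrt\varepsilon$. We improve the four bounds in turn.

- By (4.17), $X$ decreases by at least $w/C$ over each unit interval. On a shorter interval it varies by $O(w)$. So $E\le\frac32\varepsilon$.
- Lemma 4.8 gives $|\mu|\le CE/\sqrt L$.
- By (4.2), $\pm|\xi^\pm|'\ge|\xi^\pm|/C-C\varepsilon$. So $|\xi^-|\le C\varepsilon$.
- Lemma 4.9 gives $\|\rho\|_\infty\le C/w$ for $t\ge1$. Its proof also covers $w/C\le t\le1$, since the initial time can replace a good time. For $t\le w/C$ we have $\|\rho\|_\infty\le2\|\rho_0\|_\infty$, by the maximum principle for $\rho_t=\Delta\rho-\nabla c\cdot\nabla\rho+\rho^2$ with $\partial_n\rho\le0$.

This proves the claim.

*Step 3.* **No return to the origin.** Let $\varepsilon$ be small. Suppose that $\mathcal U\le1$ on $[0,t]$ and $\mathcal U(t)=0$. We show that $\mathcal U\le\frac12$ on $[0,t]$.

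For $\xi^+$ this is clear, since $|\xi^+|$ increases once it reaches $\sqrt\varepsilon/2$. Suppose that it fails for $\zeta$ along a sequence $\varepsilon_n\to0$. Apply Lemma 4.8 at times where $|\zeta|$ is maximal on $[0,t]$. In the limit, $|\zeta|^2$ has a positive maximum at $s=0$.

This point is not the right endpoint of the limit interval, where $\zeta$ vanishes. If it is the left endpoint, then $\zeta'(0)=0$, because $\mu=0$ initially. So in all cases $(|\zeta|^2)'=0$ and $(|\zeta|^2)''>0$ at $s=0$. This is impossible at such a maximum.

*Step 4.* **The topological argument.** Fix $T>0$. Let $\tau$ be the time at which
$$\frac tT+\sup_{t'\le t}\big(2\,\mathcal U(t')-1\big)_+=1 .$$
The left side is continuous and strictly increasing, and $\mathcal U\le1$ up to time $\tau$. By Step 2, $\tau$ is well defined and depends continuously on the parameter. It vanishes on $\partial\mathcal B$.

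The map that sends the parameter to $(\xi^+,\zeta)(\tau)$ is thus continuous on $\mathcal B$ and equal to the identity on $\partial\mathcal B$. By Brouwer's theorem it has a zero. For that parameter, Step 3 gives $\tau=T$.

Let $T\to\infty$ and take a convergent subsequence of these parameters. The bounds (4.18) pass to the limit and give a global trapped solution. By Step 2, $X$ decreases by at least $w/C$ on every unit interval, so $E\to0$. Theorem 2.1(ii) applies. Since $q$ is an isolated critical point, $\xi(t)\to q$.

*Step 5.* **Examples.** Let $\Omega_0$ be the union of the unit discs centred at $q_j^0=(3j,0)$, $1\le j\le k$. Choose smooth simply connected domains with
$$\Omega_0\subset\Omega_\varepsilon\subset\Omega_0\cup\big([3,3k]\times(-\varepsilon,\varepsilon)\big).$$
Their Green functions lie between $0$ and $C-\frac1{2\pi}\log|x-x'|$. As $\varepsilon\to0$, they converge in $\Omega_0$ to the Green function of $\Omega_0$. By harmonicity, the regular parts converge locally with all derivatives.

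So near $q^0$ the function $W$ converges in $C^2$ to $\frac1{2\pi}\sum\log(1-|\xi_j-q_j^0|^2)$. For small $\varepsilon$ it has a nondegenerate critical point $q^\varepsilon\to q^0$. Dominated convergence in (2.1), after taking circular means near the poles, gives $\kappa(q^\varepsilon)\to1$. ∎

*Proof of Corollary 2.4.* Part (i) follows from Theorems 2.1 and 2.3.

For (ii), suppose first that the existence time $T$ is finite. By (3.1)–(3.2), $\rho(t)$ has a weak limit as $t\to T$. Near a point that is not an atom of the limit, $\rho$ stays bounded by Lemma 3.1, and it stays bounded below by Harnack's inequality. So every atom has mass less than $8\pi$.

The Brezis–Merle inequality, applied locally, gives $\int e^{sc}\le C$ for some $s>\frac12$. By Jensen's inequality, $\int\rho\log\rho\ge s\int\rho c-C$. Since $F$ decreases, the entropy is bounded. The limit therefore has no atoms, and Lemma 3.1 contradicts blow-up.

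Thus the solution is global. The disc has no steady state of mass $8\pi$, by Pohozaev's identity. The function $W=\frac1{2\pi}\log(1-|\xi|^2)$ has the single critical point $q=0$, which is nondegenerate. There $e^{c_q}=r^{-4}$, and
$$\kappa=1,\qquad\Phi=r^2-\frac{r^4}2,\qquad\Psi=\frac{r^4\log r}4-\frac{r^6}{24}.$$
Hence $\Xi=\frac52$, and Theorems 2.1 and 2.2 give the result, in agreement with (1.4). ∎
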